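\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,esint,enumitem}
\setlist[enumerate,1]{label=\upshape(\roman*)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\G}{\operatorname{G}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\hook}{\mathbin{\lrcorner}}
\newcommand{\any}{\,\cdot\,}
\DeclareMathOperator{\Ric}{Ric}
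\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\begin{document}

\title{Asymptotically conical toric \( \Spin(7) \)-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We construct complete toric \( \Spin(7) \)-manifolds with Euclidean
  volume growth. Any finite collection of disjoint lines in
  \( \bR^4 \), with rational directions that span, occurs as the
  multi-moment image of the special orbits of such a manifold. If no
  two lines are parallel, the manifold is asymptotic to a cone with
  smooth link and holonomy \( \Spin(7) \). This gives infinitely many
  homotopy types of simply-connected asymptotically conical manifolds
  with holonomy \( \Spin(7) \). The proof is not perturbative: it rests
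  on a priori estimates for the toric equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The first complete metric with holonomy \( \Spin(7) \), found by Bryant
and Salamon~\cite{BS}, is asymptotic to a cone. Metrics of this kind
are the models for smoothing isolated singularities, and in Calabi--Yau
geometry they are plentiful: the Monge--Amp\`ere equation produces
toric cones~\cite{FOW} and asymptotically conical metrics on their
crepant resolutions~\cite{vC,Goto}. For \( \Spin(7) \) there is no such
scalar equation. The asymptotically conical examples that we know in
the literature come from ordinary differential equations in
cohomogeneity one~\cite{BS,Lehmann,Chi}. Adiabatic constructions give
infinitely many complete manifolds~\cite{Foscolo}, but they start from
a collapsed limit and the volume growth is less than Euclidean.

Madsen and Swann~\cite{MS} proposed toric geometry as a source of
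complete examples. They showed that a \( \Spin(7) \)-manifold with a
multi-Hamiltonian action of \( T^4 \) is described on a dense open set
by a symmetric matrix \( V \) of functions satisfying an elliptic
system, and that the multi-moment map \( \nu \) sends the special
orbits to a graph in \( \bR^4 \) with straight edges of rational slope.
Their examples with full holonomy are incomplete. Complete ones were
found by Cavalleri~\cite{Cavalleri} on two-torus bundles over
Calabi--Yau threefolds; these have volume growth \( r^6 \). In the
Calabi--Yau setting, Li~\cite{Li} used the corresponding ansatz to
construct metrics of Taub--NUT type on~\( \bC^3 \).

In this paper we solve the toric equations in the case of maximal
volume growth. Let \( \ell_1,\dots,\ell_n \) be any disjoint lines in
\( \bR^4 \) whose directions are rational and span \( \bR^4 \). Our main
result, Theorem~\ref{thm:main}, is that \emph{there is a complete toric
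\( \Spin(7) \)-manifold \( M \) with Euclidean volume growth whose graph
is \( \ell_1\cup\dots\cup\ell_n \). If no two of the lines are parallel,
then \( M \) is asymptotically conical, and both \( M \) and its cone
have holonomy \( \Spin(7) \).} There is no symmetry, smallness or
genericity assumption on the lines. As \( b_2(M)=n-4 \), we obtain
infinitely many simply-connected examples, with infinitely many
different cones. Here \emph{asymptotically conical} means that, as
\( R\to\infty \), the rescaled manifolds \( (M,R^{-2}g) \) converge to a
single cone with smooth compact link, smoothly away from the vertex. We
do not establish a polynomial rate of convergence or uniqueness of the
metric, and we do not treat graphs with vertices.

The method is to replace the lines by a smooth source, a device known
in supergravity as smearing. There is then no eight-manifold, but we
see in~\S\ref{sec:sources} that the base retains non-negative
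Bakry--\'Emery curvature. In~\S\ref{sec:balls} this leads to affinely
invariant estimates on geodesic balls; the normalisation is in the
spirit of the transformation theorem of Cheeger and Naber~\cite{CN}.
In~\S\ref{sec:line} we show that a smooth manifold is recovered when
the source concentrates on lines, using a two-sided argument modelled
on that of Evans and Krylov~\cite[\S17.4]{GT}. The equations with smooth
source are solved by degree theory in~\S\ref{sec:existence}. Finally,
in~\S\ref{sec:limit} we shrink the configuration of lines towards a
point and magnify. The Bishop--Gromov inequality prevents collapse, and
the limit is the required manifold.

\section{The toric equations with sources}
\label{sec:sources}

Let \( T^4=\bR^4/2\pi\bZ^4 \). We use the volume form
\( d\nu=d\nu_{0123} \) to identify the target of the multi-moment map
with the Lie algebra \( \bR^4 \), whose standard basis is
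\( e_0,\dots,e_3 \). Repeated indices are summed.

Let \( V=(V^{ij}) \) be a positive definite symmetric matrix of
functions on an open set of \( \bR^4 \). Put \( B=V^{-1} \) and
\begin{equation}
  \label{eq:omega}
  \omega^i=-\tfrac12\bigl(V^{kl}\partial_lV^{ij}
  -V^{jl}\partial_lV^{ik}\bigr)\,
  \partial_k\hook(\partial_j\hook d\nu).
\end{equation}
For a covector \( \xi \), write \( \omega^\xi=\xi_i\omega^i \). Madsen
and Swann~\cite[Prop.~3.2, Thm~3.3]{MS} associate to \( V \) and a
connection \( \theta \) on a principal \( T^4 \)-bundle a
\( \Spin(7) \)-form \( \Phi \) with metric
\begin{equation*}
  g=B(\theta,\theta)+h,\qquad h=\det(V)\,B_{ij}\,d\nu_i\,d\nu_j .
\end{equation*}
The form \( d\Phi \) vanishes at a point exactly when
\( \partial_iV^{ij}=0 \) and \( d\theta=\omega \) there; the expression
\eqref{eq:omega} is their (3.3) and~(3.4). For divergence-free \( V \)
we have \( d\omega^i=-E(V)^{ij}\,\partial_j\hook d\nu \), where
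\begin{equation}
  \label{eq:E}
  E(V)^{ij}=V^{kl}\partial_k\partial_lV^{ij}
  -\partial_lV^{ik}\,\partial_kV^{jl}
  =\partial_k\partial_l\bigl(V^{ij}V^{kl}-V^{ik}V^{jl}\bigr).
\end{equation}
This tensor is symmetric and divergence-free, and \( E(V)=0 \) is their
second order system.

\begin{definition}
  A \emph{solution with source \( \Gamma \)} is a smooth, positive
  definite, divergence-free \( V \) on an open set of \( \bR^4 \) such
  that \( E(V)=-2\pi\Gamma \), with \( \Gamma \) positive
  semi-definite. It is \emph{complete} if \( h \) is complete.
\end{definition}

The sources that we wish to approximate are sums of the measures
\begin{equation*}
  [x,u]\colon\chi\longmapsto u\otimes u\int_{\bR}\chi(x+tu)\,dt ,
\end{equation*}
with \( u\in\bZ^4 \) primitive. Such a source gives \( \omega \) the
flux \( 2\pi u \) through a sphere linking the line. For example,
\( V=I+e_0\otimes e_0/(2\dist(\any,\bR e_0)) \) has source
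\( [0,e_0] \), and describes the product of Taub--NUT space with
\( \bR\times T^3 \).

For \( P\in\GL(4,\bR) \) and \( \lambda>0 \), the substitution
\begin{equation}
  \label{eq:rescale}
  \nu'=P\nu,\qquad V'=\lambda PVP^t,\qquad
  \Gamma'=\lambda^2P\Gamma P^t
\end{equation}
takes solutions to solutions. We call it a \emph{rescaling}. It
multiplies \( h \) by \( \lambda^3(\det P)^2 \) and sends \( [x,u] \) to
\( [Px,\lambda^2\abs{\det P}Pu] \).

We give the base the measure \( \mu=\det(V)\,d\nu \), for which the
Laplacian of \( h \) is
\( \Delta=\det(V)^{-1}V^{ij}\partial_i\partial_j \). Norms are taken
with respect to \( h \) on the base and \( B \) on the Lie algebra, and
\( \nabla B \) denotes the derivative of the matrix~\( B \). Note that
\eqref{eq:omega} gives
\begin{equation}
  \label{eq:omega-bound}
  \abs{\omega^\xi}\leqslant C\abs{(\nabla B)(V\xi,\any)}.
\end{equation}

\begin{lemma}
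  \label{lem:sub}
  For any solution and any non-zero \( X\in\bR^4 \), we have
  \begin{equation*}
    \Delta B(X,X)\geqslant\abs{(\nabla B)(X,\any)}^2,\qquad
    \Delta\log B(X,X)\geqslant0.
  \end{equation*}
  There are universal \( \delta,c>0 \) such that, for any complete flag
  \( W_1\subset\dots\subset W_4=\bR^4 \), the function
  \( \psi=\prod_m\det(B|_{W_m})^{-\delta} \) satisfies
  \( -\Delta\psi\geqslant c\abs{\nabla B}^2\psi \).
\end{lemma}

\begin{proof}
  Rescale so that \( V=I \) at the point in question and the flag is
  the standard one. Put \( T_{ijk}=\partial_kV^{ij} \). For fixed
  \( i \), the equation gives
  \begin{equation*}
    \Delta B_{ii}=2\pi\Gamma^{ii}
    +\sum_{j,k}\bigl(2T_{ijk}^2-T_{ijk}T_{ikj}\bigr),
  \end{equation*}
  which proves the first inequality. Subtracting the gradient terms, we
  get
  \begin{equation*}
    \Delta\log\det(B|_{W_m})\geqslant\sum_{i<m}\Bigl(
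    \tfrac12\sum_{j,k}(T_{ijk}-T_{ikj})^2
    +\sum_{j\geqslant m}\sum_kT_{ijk}^2\Bigr).
  \end{equation*}
  The case \( m=1 \) is the second inequality. If the right-hand side
  vanishes for every \( m \), then \( T \) is totally symmetric and
  \( T_{ijk}=0 \) for \( i\ne j \). The remaining components
  \( T_{iii} \) vanish as \( V \) is divergence-free. So the sum over
  \( m \) is at least \( c\abs T^2 \). The gradients of the functions
  \( \log\det(B|_{W_m}) \) are bounded by \( C\abs T \), so the last
  claim holds for small~\( \delta \).
\end{proof}

\subsection{Partial quotients}

A source prevents \( \omega \) from being the curvature of a torus
bundle, but only in the directions that it involves. Suppose
\( W\leqslant\bR^4 \) is a subspace of dimension \( m \), that
\( \Gamma \) takes values in \( S^2W \) on an open set \( \cU \), and
that \( \omega^\xi \) is exact there for each \( \xi \) in the
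annihilator \( W^\circ \). Then
\begin{equation*}
  Y_W=\cU\times(\bR^4/W)
\end{equation*}
has a connection \( \bar\theta \) with curvature \( \omega \) modulo
\( W \). Let \( Q=(V|_{W^\circ})^{-1} \) be the form induced by \( B \)
on \( \bR^4/W \). We give \( Y_W \) the metric
\( Q(\bar\theta,\bar\theta)+h \) and the product of \( \mu \) with
Lebesgue measure. This measure is \( e^{-\phi}\vol \), where
\( \phi=-\frac12\log\det(B|_W) \).

\begin{lemma}
  \label{lem:ricci}
  On \( Y_W \) we have
  \( \Ric+\Hess\phi\geqslant\frac1m\,d\phi\otimes d\phi \), the
  right-hand side being zero if \( m=0 \). Thus \( Y_W \) satisfies the
  curvature-dimension condition \( CD(0,8) \). In particular, so does
  the base \( (\cU,h,\mu) \) of any solution.
\end{lemma}

\begin{proof}
  Take the point to be the origin, with \( V(0)=I \). Suppose first
  that \( \Gamma(0)=0 \). Then \( d\omega \) vanishes at \( 0 \), so
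  there is a local connection with \( d\theta=\omega+O(\abs\nu^2) \).
  Hence \( d\Phi=O(\abs\nu^2) \). The Ricci tensor of a
  \( \Spin(7) \)-structure is given by the torsion and its first
  derivative~\cite{Ivanov}, so it vanishes over~\( 0 \). O'Neill's
  formula for the quotient by \( W \) now gives the inequality at
  \( 0 \), cf.~\cite{Lott}.

  In general, write \( \Gamma(0)=\sum X\otimes X \) with \( X\in W \),
  and put
  \begin{equation*}
    v=\tfrac\pi3\sum\dist(\any,\bR X)^2\,X\otimes X .
  \end{equation*}
  This is divergence-free, vanishes to second order at \( 0 \), and has
  Euclidean Laplacian \( 2\pi\Gamma(0) \). So \( E(V+v) \) vanishes at
  \( 0 \), and the first case applies to \( V+v \). Adding \( v \) leaves
  \( Q \) and the one-jet of each \( \omega^\xi \),
  \( \xi\in W^\circ \), unchanged. To second order, it changes \( h \)
  by \( (\tr v)I-v \) and \( \phi \) by \( \frac12\tr v \). By the formula
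  for the linearised Ricci tensor, \( \Ric \) changes at \( 0 \) by the
  horizontal tensor
  \( -\pi((\tr\Gamma)I-\Gamma)-\frac12\Hess\tr v \). Hence
  \( \Ric+\Hess\phi \) for \( V \) exceeds that for \( V+v \) by
  \( \pi((\tr\Gamma)I-\Gamma)\geqslant0 \).
\end{proof}

\section{Estimates on geodesic balls}
\label{sec:balls}

We write \( \cB(x,r) \) for a geodesic ball of \( h \), and
\( D(x,\rho) \) for a Euclidean ball. All geodesic balls are assumed to
have a large fixed multiple that is relatively compact in the domain.
The symbols \( \lesssim \) and \( \approx \) denote inequalities, of
numbers or of quadratic forms, up to constants that are universal in
this section. Averages over geodesic balls are taken with respect to
\( \mu \), and \( \abs\cB \) is Euclidean volume.

The condition \( CD(0,8) \) has the following standard consequences for
\( \cB=\cB(x,r) \), see~\cite{Lott,CC96,SC}.
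\begin{enumerate}[label=\upshape(\alph*)]
\item\label{it:BG} The ratio \( \mu(\cB(x,r))/r^8 \) is non-increasing
  in \( r \).
\item\label{it:seg} For \( f\geqslant0 \), the integral of \( f \) along
  a minimising geodesic, averaged over all pairs of end points in
  \( \cB \), is \( \lesssim r\fint_{2\cB}f \). This is the segment
  inequality; it implies the Poincar\'e inequality.
\item\label{it:mean} If \( f\geqslant0 \) is subharmonic, then
  \( \sup_\cB f\lesssim\fint_{2\cB}f \).
\item\label{it:harnack} If \( f\geqslant0 \) is superharmonic on
  \( 4\cB \), then
  \( \fint_\cB(f+r^2\abs{\Delta f})\lesssim\inf_\cB f \).
\end{enumerate}
The last of these is the weak Harnack inequality, combined with a
cut-off function whose Laplacian is \( O(r^{-2}) \). In addition, the
positive supersolution \( \psi \) of Lemma~\ref{lem:sub} gives the Hardy
inequality
\begin{equation}
  \label{eq:hardy}
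  \int\abs{\nabla B}^2f^2\,d\mu\lesssim\int\abs{\nabla f}^2\,d\mu
\end{equation}
for compactly supported \( f \). Below, the distance between positive
definite forms is that of the symmetric space
\( \GL(4,\bR)/\operatorname{O}(4) \).

\begin{proposition}
  \label{prop:ball}
  For each ball \( \cB=\cB(x,r) \) of a solution there is a positive
  definite form \( B_\cB \) such that
  \begin{enumerate}
  \item \( B\lesssim B_\cB \) on \( \cB \), and
    \( \fint_\cB\dist(B,B_\cB)\lesssim1 \);
  \item \( \mu(\cB)\approx r^4(\det B_\cB)^{1/2} \) and
    \( \abs\cB\approx r^4(\det B_\cB)^{3/2} \);
  \item \( \cB\subset x+C\cE_\cB \), where
    \( \cE_\cB=\{v:B_\cB(v,v)\leqslant r^2\det B_\cB\} \).
  \end{enumerate}
\end{proposition}

By (i) and \ref{it:BG}, we have \( B\approx B_\cB \) on at least half of
the measure of \( \cB \). Also \( B_{\cB'}\approx B_\cB \) when
\( \cB'\subset\cB \), with constants depending on the ratio of the
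radii. We refer to this as \emph{doubling}. There is a rescaling after
which \( r=1 \) and \( B_\cB=I \); we then say that \( \cB \) is
\emph{normalised}.

\begin{proof}
  Inequality \eqref{eq:hardy} gives
  \( r^2\fint_{4\cB}\abs{\nabla B}^2\lesssim1 \). By \ref{it:seg}, there
  is a value \( B_\cB \) of \( B \) with
  \( \fint_{2\cB}\dist(B,B_\cB)\lesssim1 \). Applying \ref{it:mean} to
  the positive part of \( \log(B(X,X)/B_\cB(X,X)) \) proves~(i).

  Now normalise \( \cB \). Then \( V\gtrsim I \), so
  \( I\lesssim h\lesssim\det(V)I \) on \( \cB \). This gives (iii) and
  \( \abs\cB\lesssim1 \). Since \( \det V\gtrsim1 \) on \( \cB \), and
  \( \det V\lesssim1 \) on half of its measure, we have
  \( \abs\cB\approx\mu(\cB) \). The same holds for \( \frac12\cB \). The
  function \( \chi=(1-d(x,\any))_+ \) has compact support in
  \( \bR^4 \), and its Euclidean gradient is
  \( \lesssim(\det V)^{1/2}\lesssim\det V \). The Euclidean Sobolev
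  inequality therefore gives
  \( \abs{\frac12\cB}^{3/4}\lesssim\mu(\cB) \). Thus
  \( \mu(\cB)\approx1 \), which is~(ii).
\end{proof}

\subsection{Directions without sources}

Proposition~\ref{prop:ball} bounds \( B \) from above. It cannot be
bounded from below in general, as the orbits degenerate over a line.
However, lower bounds do hold modulo the directions of the source. In
the next two lemmas, \( W \) is such that \( Y_W \) is defined over the
multiples of \( \cB \) that we use.

\begin{lemma}
  \label{lem:cover}
  If \( \cB \) is normalised, then \( Q\approx I \) on \( \cB \).
\end{lemma}

\begin{proof}
  Put \( N=\dim Y_W \), and let \( J(t) \) be the density of the measure
  in polar coordinates along a minimising geodesic. The Riccati
  inequality and \( \Ric+\Hess\phi\geqslant0 \) give
  \begin{equation*}
    (\log J)'\leqslant\frac{N-1}t
    -2\frac{d}{dt}\Bigl(\frac1t\int_0^t\phi\Bigr),
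  \end{equation*}
  see Wei and Wylie~\cite{WW}. Integrating, a ball in \( Y_W \) with
  centre \( y \) and radius \( R \) has measure at most
  \begin{equation}
    \label{eq:WW}
    CR^N\exp\bigl(\phi(y)-2\inf\phi\bigr),
  \end{equation}
  the infimum being over the ball.

  Choose \( y \) over a point of \( \cB \) where \( B\approx I \). By
  \eqref{eq:WW}, the ball of radius \( 5 \) about \( y \) has measure
  \( \lesssim1 \). Let \( x'\in\cB \). Move horizontally from \( y \) to
  the fibre over \( x' \), then at most a unit distance in that fibre,
  and then horizontally again. This shows that, over every point of
  \( \cB \), our ball contains a translate of the unit ellipsoid of
  \( Q(x') \). Hence \( \mu(\cB)\det Q(x')^{-1/2}\lesssim1 \). As
  \( \mu(\cB)\approx1 \) and \( Q\lesssim I \), the claim follows.
\end{proof}

\begin{lemma}
  \label{lem:bochner}
  Let \( \cB \) be normalised and let \( Q_0\approx I \) be a constant
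  form on \( \bR^4/W \). Suppose that, for each \( \xi \) in an
  orthonormal basis of \( W^\circ \), there is a primitive
  \( \beta^\xi \) of \( \omega^\xi \) on \( 2\cB \) with
  \( \fint_{2\cB}(\abs{Q-Q_0}+\abs{\beta^\xi}^2)\leqslant\epsilon \).
  Then \( Q\geqslant Q_0-C\epsilon I \) on~\( \cB \).
\end{lemma}

\begin{proof}
  Fix a unit \( \xi\in W^\circ \). Subtract from \( \beta^\xi \) the
  differential of the function in \( H^1_0(2\cB) \) that minimises the
  \( L^2 \)-norm of the result~\( \beta \). Then
  \( \xi(\bar\theta)-\beta \) is closed and co-closed on the weighted
  manifold \( Y_W \). Its squared norm is \( V(\xi,\xi)+\abs\beta^2 \),
  and this is subharmonic by Bochner's formula and
  Lemma~\ref{lem:ricci}. Applying \ref{it:mean} to the positive part of
  \( V(\xi,\xi)+\abs\beta^2-Q_0^{-1}(\xi,\xi) \) gives
  \( Q^{-1}\leqslant Q_0^{-1}+C\epsilon I \).
\end{proof}

Our first application is a Liouville theorem. Results of this type for
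\( \G_2 \)-structures, under conditions on the orbits, are given by Yao
and Zhou~\cite{YZ}.

\begin{proposition}
  \label{prop:liouville}
  A complete solution on a connected open set of \( \bR^4 \), with
  \( \Gamma=0 \) and \( \omega \) exact, is constant.
\end{proposition}

\begin{proof}
  Lemma~\ref{lem:cover} with \( W=0 \) gives \( B\approx B_\cB \) on
  every ball. After rescaling we thus have \( B\approx I \) everywhere,
  and by completeness the domain is \( \bR^4 \). For \( X=e_i+e_j \),
  \( i\leqslant j \), let \( M_X=\sup B(X,X) \). By Lemma~\ref{lem:sub}
  and \ref{it:harnack},
  \begin{equation*}
    \fint_{\cB(0,r)}\bigl(M_X-B(X,X)
    +r^2\abs{(\nabla B)(X,\any)}^2\bigr)\to0
    \qquad\text{as \( r\to\infty \).}
  \end{equation*}
  By \eqref{eq:omega-bound} and the Poincar\'e lemma in \( L^2 \) on
  Euclidean balls, Lemma~\ref{lem:bochner} applies to \( \cB(0,r) \)
  with \( \epsilon\to0 \), taking for \( Q_0 \) the average of \( B \).
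  Hence \( B(X,X)=M_X \) everywhere, and these values determine~\( B \).
\end{proof}

The local estimate now follows by a blow-up argument, like that of
Anderson for stationary vacuum metrics~\cite{Anderson}.

\begin{proposition}
  \label{prop:local}
  Let \( V\geqslant I \) be a solution on \( D(0,2) \) with
  \( \norm\Gamma_{C^2}\leqslant K \), the norm being Euclidean. Then
  \( \abs{\nabla B}\leqslant C(K) \) on \( D(0,1) \).
\end{proposition}

\begin{proof}
  We have \( h\geqslant I \), so geodesic balls lie in Euclidean balls of
  the same radius. If the claim fails, point selection gives solutions
  \( V_j \) and points \( x_j\in D(0,\frac32) \) such that
  \( S_j=\abs{\nabla B_j}(x_j)\to\infty \), and
  \( \abs{\nabla B_j}\leqslant2S_j \) on \( \cB(x_j,j/S_j) \). Move
  \( x_j \) to the origin and rescale so that \( V_j(0)=I \) and \( h \)
  is multiplied by \( S_j^2 \). In \eqref{eq:rescale} we then have
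  \( P^{-1}\to0 \) and \( \lambda=(S_j^2\det V_j(x_j))^{-1}\to0 \). So the
  new sources tend to zero in \( C^2 \) on every Euclidean ball.

  On each geodesic ball about the origin, \( V_j \) is bounded above and
  below and is Lipschitz. Schauder estimates for \eqref{eq:E} give a
  subsequence converging in \( C^3_{\mathrm{loc}} \) to a complete
  solution, on a connected open set, with \( \Gamma=0 \) and
  \( \abs{\nabla B}(0)=1 \). Every two-cycle in this set bounds in
  \( \bR^4 \), where \( d\omega_j\to0 \) locally uniformly. So the limit
  \( \omega \) is exact, contradicting Proposition~\ref{prop:liouville}.
\end{proof}

If \( V \) is in addition bounded at some point of \( D(0,\frac12) \),
then it is bounded on a Euclidean ball of definite size about that
point, and Schauder estimates control its higher derivatives there.

\section{Behaviour near a line}
\label{sec:line}

We now let the source concentrate. Let \( \cU\subset\bR^4 \) be open and
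convex, and let \( \ell_p=x_p+\bR u_p \), \( p=1,\dots,n \), be lines
that are disjoint in \( \cU \), with \( u_p\in\bZ^4 \) primitive.
Consider complete solutions \( V_j \) on \( \bR^4 \) with the following
properties on each compact subset \( K\subset\cU \), for large~\( j \).
\begin{enumerate}[label=\upshape(H\arabic*)]
\item\label{it:H1} The source is the mollification of
  \( \sum_p[x_p,u_p] \) at a scale \( \varepsilon_j\to0 \).
\item\label{it:H2} There is an \( r>0 \) such that the forms
  \( B_{\cB(x,r)} \), \( x\in K \), are bounded above and below,
  independently of \( j \).
\end{enumerate}
In this section, constants may depend on those in \ref{it:H2}, on the
\( u_p \), and on the distance between the lines near~\( K \).

By Proposition~\ref{prop:ball}, we have \( V_j\gtrsim I \), and small
geodesic balls lie in small Euclidean balls. Away from the lines,
Lemma~\ref{lem:cover} with \( W=0 \) bounds \( V_j \) from above.
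Proposition~\ref{prop:local} then shows that a subsequence converges
smoothly there to a solution \( V \) with zero source. Its form
\( \omega \) has flux \( 2\pi u_p \) around \( \ell_p \). So \( \omega \)
is the curvature of a principal \( T^4 \)-bundle, and we obtain a toric
\( \Spin(7) \)-structure over the complement of the lines. Our aim is to
extend it.

\subsection{Uniform estimates}

We work in a small Euclidean ball centred on one line, and drop the
index \( j \). Choose integral coordinates \( \nu=(\nu_0,z) \) in which
the line is \( z=0 \) and \( u=e_0 \). Indices \( a,b \) run from \( 1 \)
to~\( 3 \). Take \( W=\bR u \) and put \( w=V^{00} \).

Lemma~\ref{lem:cover} gives \( Q\approx I \). Since
\( Q\leqslant B\lesssim I \) and \( \det B=B_{00}\det Q \), the
determinant of \( B \) is comparable to the product of its diagonal
entries. Therefore
\begin{equation}
  \label{eq:shape}
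  B\approx\diag(w^{-1},1,1,1),\qquad
  h\approx d\nu_0^2+w\abs{dz}^2,\qquad \mu\approx w\,d\nu .
\end{equation}
Let \( A\approx I \) be the inverse of the block \( (B_{ab}) \), so that
\( wA^{ab}=V^{00}V^{ab}-V^{0a}V^{0b} \). The \( 00 \)-component of
\eqref{eq:E} is an equation on each slice \( \nu_0=\mathrm{const} \):
\begin{equation}
  \label{eq:slice}
  \partial_a\partial_b(wA^{ab})=-2\pi\gamma(z).
\end{equation}
Here \( \gamma\geqslant0 \) has integral one and is supported where
\( \abs z\lesssim\varepsilon \).

We use the following result of Fabes and Stroock~\cite[\S2]{FS}. For a
uniformly elliptic operator \( A^{ab}\partial_a\partial_b \) in three
dimensions, Green's functions and non-negative solutions of the adjoint
equation are doubling weights on interior balls, and satisfy a reverse
H\"older inequality with an exponent \( q>3/2 \). The constants depend
only on the ellipticity. By \eqref{eq:slice}, \( w \) is a superposition
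of such functions, so it has the same properties and is an
\( A_\infty \)-weight. In particular,
\begin{equation}
  \label{eq:FS}
  \text{if \( w\leqslant\Lambda \) on a fixed proportion of a ball in a
  slice, then \( \Bigl(\fint w^q\Bigr)^{1/q}\lesssim\Lambda \)}
\end{equation}
on that ball and on fixed multiples of it. As \( w \) is bounded away
from the line, it is uniformly bounded in \( L^q \) on every slice.

Fix a point \( x=(x_0,0) \) of the line, and put
\( \Box_s=\{\abs{\nu_0-x_0}<s,\ \abs z<s^2\} \).

\begin{lemma}
  \label{lem:box}
  For \( C\sqrt\varepsilon\leqslant s\leqslant c \), we have
  \( B_{\cB(x,s)}(u,u)\approx s^2 \) and
  \( \cB(x,cs)\subset\Box_s\subset\cB(x,Cs) \). On a fixed proportion of
  the slices of \( \Box_s \), we have
  \( (\fint w^q)^{1/q}\lesssim s^{-2} \).
\end{lemma}

\begin{proof}
  Put \( \cB=\cB(x,s) \) and \( \rho=sB_\cB(u,u)^{1/2} \). Balls of fixed
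  radius in the seven-manifold \( Y_W \) have measure \( \gtrsim1 \), so
  by \ref{it:BG} those of radius \( s \) have measure \( \gtrsim s^8 \).
  At a point of \( \cB \) where \( B\approx B_\cB \), the bound
  \eqref{eq:WW} for this measure is \( Cs^7B_\cB(u,u)^{1/2} \). Thus
  \( \rho\gtrsim s^2 \), and we may assume that the support of
  \( \gamma \) lies in \( \abs z<\rho \).

  By Proposition~\ref{prop:ball} and \eqref{eq:shape}, \( \cB \) lies in
  a box with sides comparable to \( s,\rho,\rho,\rho \), and
  \( w\lesssim s^2/\rho^2 \) on a fixed proportion of the volume of that
  box. So \eqref{eq:FS} applies, with \( \Lambda\approx s^2/\rho^2 \), on
  a fixed proportion of its slices. On such a slice, test
  \eqref{eq:slice} with a cut-off function at scale \( \rho \). This
  gives \( 1\lesssim s^2/\rho \), so \( \rho\approx s^2 \).

  On the same slice, the distance from \( x \) has Euclidean gradient
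  \( \lesssim w^{1/2} \). As \( 2q>3 \), Morrey's inequality bounds its
  oscillation on \( \abs z\lesssim\rho \) by \( Cs \). By
  \eqref{eq:shape}, any point of the box is joined to this slice by a
  segment of length \( \lesssim s \). Adjusting \( s \) by constant
  factors gives the stated assertions.
\end{proof}

Let \( \cA=\{e_a+e_b:a\leqslant b\} \), and define
\begin{equation*}
  o(s)=\sum_{X\in\cA}\Bigl(\sup_{\cB(x,s)}B(X,X)
  -\inf_{\cB(x,s)}Q(X,X)\Bigr).
\end{equation*}
This is non-decreasing in \( s \). As \( Q\leqslant B \), it controls the
oscillations of \( Q \) and \( A \), and also the difference
\( B(X,X)-Q(X,X)=B(X,u)^2/B(u,u) \).

\begin{lemma}
  \label{lem:holder}
  There is an \( \alpha>0 \) such that \( o(s)\lesssim s^\alpha \) for
  \( C\sqrt\varepsilon\leqslant s\leqslant c \).
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:box}, there is a constant \( L \) such that
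  \( \cB(x,2s)\subset\Box\subset\cB(x,Ls/16) \) for a box \( \Box \) of
  size comparable to \( \Box_s \). Rescale with
  \( P=\diag(s^{-1},s^{-2},s^{-2},s^{-2}) \) and \( \lambda=s^4 \). This
  preserves \( Q \) and \( (B_{ab}) \), and normalises \( \cB(x,s) \) up
  to constants. In the new coordinates we write \( \cB_r=\cB(x,r) \) and
  again \( u=e_0 \), and put
  \begin{equation*}
    o=o(L),\qquad \Theta=o(L)-o(1),\qquad M_X=\sup_{\cB_L}B(X,X).
  \end{equation*}
  The function \( M_X-B(X,X) \) is non-negative and superharmonic on
  \( \cB_L \), with infimum at most \( \Theta \) on \( \cB_1 \). So
  Lemma~\ref{lem:sub} and \ref{it:harnack} give
  \begin{equation}
    \label{eq:drop}
    \fint_{\cB_{L/4}}\bigl(M_X-B(X,X)
    +\abs{(\nabla B)(X,\any)}^2\bigr)\lesssim\Theta.
  \end{equation}

  Put \( \varphi=B(X,u) \) and \( f^2=\varphi^2/B(u,u) \), so that
  \( f^2\leqslant o \). We have
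  \( \abs{\nabla\varphi}\lesssim\abs{(\nabla B)(X,\any)} \). For small
  fixed \( \sigma \), Lemma~\ref{lem:box} gives
  \( \varphi^2\lesssim\sigma^2o \) on \( \cB_\sigma \). Hence the
  Poincar\'e inequality and \eqref{eq:hardy} imply
  \begin{equation*}
    \fint_{\cB_{L/8}}\varphi^2(1+\abs{\nabla B}^2)
    \lesssim\sigma^2o+C_\sigma\Theta .
  \end{equation*}
  For the standard flag, the function \( \psi \) of Lemma~\ref{lem:sub}
  is comparable to \( w^{4\delta} \). So \ref{it:harnack} gives
  \( \fint_{\cB_{L/8}}w^{4\delta}(1+\abs{\nabla B}^2)\lesssim1 \). Use
  \( f^2\lesssim\Lambda\varphi^2 \) where \( w\leqslant\Lambda \), and
  \( f^2\leqslant o \) elsewhere. We obtain
  \begin{equation*}
    \fint_{\cB_{L/8}}f^2(1+\abs{\nabla B}^2)
    \lesssim\Lambda(\sigma^2o+C_\sigma\Theta)+\Lambda^{-4\delta}o .
  \end{equation*}
  Given \( \tau>0 \), choose first \( \Lambda \) and then \( \sigma \) so
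  that the right-hand side is at most
  \( \epsilon=\tau o+C_\tau\Theta \), where \( C_\tau\geqslant1 \).

  Let \( Q_0 \) be the average of \( Q \) over \( \cB_{L/8} \). With
  \eqref{eq:drop}, we get \( \fint\abs{Q-Q_0}\lesssim\epsilon \) and
  \( \abs{Q_0(X,X)-M_X}\lesssim\epsilon \). At each point, the covector
  \( \xi=Q(X,\any) \) annihilates \( u \), and
  \( V\xi=X-\varphi u/B(u,u) \). So \eqref{eq:omega-bound} gives
  \( \abs{\omega^\xi}\lesssim\abs{(\nabla B)(X,\any)}
  +\abs f\abs{\nabla B} \). Therefore
  \( \fint_{\cB_{L/8}}\abs{\omega^a}^2\lesssim\epsilon \) for
  \( a=1,2,3 \). In Euclidean norms, this says
  \begin{equation*}
    \int_\Box\bigl(\abs{\partial_0\hook\omega^a}^2
    +w^{-1}\abs{\omega^a|_{\mathrm{slice}}}^2\bigr)\,d\nu
    \lesssim\epsilon .
  \end{equation*}

  By Lemma~\ref{lem:box}, there is a slice of \( \Box \) on which
  \( \norm w_{L^{3/2}}\lesssim1 \) and
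  \( \int w^{-1}\abs{\omega^a|_{\mathrm{slice}}}^2\lesssim\epsilon \).
  H\"older's inequality gives
  \( \norm{\omega^a|_{\mathrm{slice}}}_{L^{6/5}}^2\lesssim\epsilon \)
  there. So on this slice \( \omega^a \) has a primitive with squared
  \( L^2 \)-norm \( \lesssim\epsilon \), see~\cite{IL}. Extend it to
  \( \Box \) by integrating \( \partial_0\hook\omega^a \) in \( \nu_0 \).
  The resulting primitive \( \beta^a \) has no \( d\nu_0 \)-component,
  so by \eqref{eq:shape} the density \( \abs{\beta^a}^2\mu \) is
  comparable to the Euclidean one. Thus
  \( \fint_{\cB_2}\abs{\beta^a}^2\lesssim\epsilon \).

  Lemma~\ref{lem:bochner} now gives \( Q\geqslant Q_0-C\epsilon I \) on
  \( \cB_1 \), and hence \( o(1)\lesssim\epsilon \). Fixing \( \tau \)
  small, we have \( o(1)\leqslant\frac12o(L)+C(o(L)-o(1)) \). So
  \( o(1)\leqslant\vartheta\,o(L) \) for a constant \( \vartheta<1 \), and
  the lemma follows by iteration.
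\end{proof}

\subsection{Smoothness of the limit}

We return to the limit \( V \). Put \( b=\abs z^{1/2} \). Below,
\( \alpha\in(0,1) \) is allowed to decrease from line to line.

Consider a point off the line, and the box around it with sides
comparable to \( b,b^2,b^2,b^2 \). Rescale as in the last proof, with
\( s=b \). By Lemma~\ref{lem:box}, Lemma~\ref{lem:cover} with \( W=0 \),
and Proposition~\ref{prop:local}, \( V \) is then uniformly positive and
bounded with all derivatives. In particular \( w\approx\abs z^{-1} \).
By Lemma~\ref{lem:holder}, \( A \) extends continuously to the line. If
\( A_0 \) is its value on the line in the given slice, then
\( A-A_0 \) and the rescaled entries \( V^{0a} \) are \( O(b^\alpha) \).
By interpolation, so are their rescaled derivatives, up to any fixed
order.

Equation \eqref{eq:slice} now gives
\( A_0^{ab}\partial_a\partial_bw=O(\abs z^{-3}b^\alpha) \) for
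\( z\ne0 \). Subtracting the Newtonian potential of the right-hand side,
which is \( O(\abs z^{-1}b^\alpha) \), leaves a harmonic function that is
\( O(\abs z^{-1}) \). The flux of \( \omega^0 \) is \( 2\pi \), and this
determines the coefficient of the pole:
\begin{equation*}
  w=\frac{1+O(b^\alpha)}{2(\det A_0)^{1/2}\abs{A_0^{-1/2}z}}.
\end{equation*}
Again, derivatives of the error are controlled by interpolation.

On each slice, \( \zeta=A(\nu)^{-1/2}z \) is a \( C^1 \) coordinate near
\( z=0 \). In the coordinates \( (\nu_0,\zeta) \), we have
\begin{equation}
  \label{eq:model}
  g=(\det A)\,d\nu_0^2+(A^{-1})_{ab}\theta^a\theta^b
  +(\det A)^{1/2}\Bigl(\frac{\abs{d\zeta}^2}{2\abs\zeta}
  +2\abs\zeta(\theta^0)^2\Bigr)+O(b^\alpha).
\end{equation}
The error term and \( A \) have first derivatives \( O(b^{\alpha-1}) \)
with respect to \( g \). Let \( \theta_H \) be the standard connection of
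the Hopf map \( \bC^2\setminus\{0\}\to\bR^3\setminus\{0\} \). With
\( \theta^0=\theta_H \), the bracket in \eqref{eq:model} is the flat
metric on \( \bC^2 \). The two-forms \( \omega^0-d\theta_H \) and
\( \omega^a \) are closed with zero periods. They have size
\( O(b^{\alpha-2}) \) and \( O(b^{\alpha-1}) \) respectively, and each
derivative costs a factor \( b^{-1} \).

To choose primitives, redefine \( b=\abs\zeta^{1/2} \) and view the base
as the product of a region of the \( (\nu_0,b) \) half-plane with
\( S^2 \). First subtract the differential of the co-exact primitive on
each sphere. The mixed components are then closed, hence exact, on each
sphere; remove them using primitives of mean zero. Both steps respect
the scale-invariant estimates. What remains is a form
\( F(\nu_0,b)\,db\wedge d\nu_0 \), which we integrate in \( b \) inwards
from a fixed positive value. In a suitable gauge, we therefore have
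\begin{equation*}
  \theta^0=\theta_H+\beta^0,\qquad\theta^a=dt^a+\beta^a,
\end{equation*}
with \( \beta^0=O(b^{\alpha-1}) \), \( \nabla\beta^0=O(b^{\alpha-2}) \),
\( \beta^a=O(1) \) and \( \nabla\beta^a=O(b^{\alpha-1}) \).

The bundle is now identified with an open set of
\( T^3\times\bR\times(\bC^2\setminus\{0\}) \). In the standard
coordinates, \( g \) is uniformly positive and
\( \partial g=O(b^{\alpha-1}) \), where \( b \) is comparable to the
distance from \( Z=T^3\times\bR\times\{0\} \). So \( g \) extends over
\( Z \) as a metric in \( C^\alpha\cap W^{1,2} \).

Such a metric has \( C^{1,\alpha} \) harmonic coordinates \( y^i \) on
balls of a definite size. Schauder estimates on balls of radius \( cb \)
give \( \partial^2y^i=O(b^{\alpha-1}) \), so the functions
\( g^{ij}=g(dy^i,dy^j) \) lie in \( C^\alpha\cap W^{1,2} \). Off \( Z \)
the metric is Ricci-flat, so
\( \Delta g^{ij}=2g(\nabla dy^i,\nabla dy^j) \). As \( Z \) has
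codimension four, this holds weakly everywhere. It is an elliptic system
with quadratic growth in the gradient, whose H\"older continuous weak
solutions are smooth, with estimates~\cite[Ch.~VI]{Giaquinta}. Thus
\( g \) is smooth in harmonic coordinates. The torus acts by isometries
and so acts smoothly, the parallel form \( \Phi \) extends over \( Z \),
and \( \nu \) is a multi-moment map.

Finally, we compare the distance functions \( d_j \) of \( h_j \) with the
distance \( d \) on the orbit space of the limit, as long as the relevant
balls remain in a compact subset of \( \cU \). The \( d_j \) are
asymptotically equicontinuous, by Lemma~\ref{lem:box}. Paths avoiding
the lines give \( \limsup d_j\leqslant d \). Conversely, let
\( f=d(x,\any) \). Its gradient for \( h_j \) is at most \( 1+o(1) \)
outside any fixed tube around the lines, and is
\( O(\abs z^{-1/2}) \) inside. As \( w_j \) is bounded in \( L^q \), the
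measures \( \mu_j \) converge to \( \mu \), and
\( \int\abs z^{-1/2}\,d\mu_j \) over a thin tube is uniformly small. The
segment inequality \ref{it:seg} for \( h_j \), applied to small balls
about \( x \) and \( y \), then gives
\( d(x,y)\leqslant\liminf d_j(x,y) \).

We have proved the following.

\begin{theorem}
  \label{thm:compact}
  Assume \ref{it:H1} and \ref{it:H2}. Then a subsequence of \( V_j \)
  converges smoothly away from the lines, and the limit defines a smooth
  toric \( \Spin(7) \)-manifold \( M \). The multi-moment map induces a
  homeomorphism \( M/T^4\to\cU \). The stabiliser over \( \ell_p \) is the
  circle generated by \( u_p \), and the other stabilisers are trivial.

  The curvature of \( M \) over a compact set is bounded in terms of the
  \( u_p \), the distance between the lines, and the constants in
  \ref{it:H2}, on a neighbourhood of that set. Distances and measures on
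  the base converge, so Proposition~\ref{prop:ball} also holds on
  \( M/T^4 \). \qed
\end{theorem}

\section{Solutions with smooth sources}
\label{sec:existence}

Let \( \Gamma \) be smooth, divergence-free and positive semi-definite on
\( \bR^4 \), with
\begin{equation}
  \label{eq:decay}
  \abs{\partial^k\Gamma}\leqslant K\abs\nu^{-3-k}
  \qquad\text{for \( \abs\nu\geqslant R \) and \( k\leqslant2 \).}
\end{equation}
We seek a solution that tends to \( I \) at infinity. Any such solution is
complete, and has \( V\geqslant I \) by Lemma~\ref{lem:sub} and the
maximum principle. In this section we write \( Z=V-I \), and norms of
\( Z \) and \( \Gamma \) are Euclidean. We begin with a rigidity statement
of positive mass type.

\begin{lemma}
  \label{lem:mass}
  Let \( V\geqslant I \) be a solution with zero source on
  \( \abs\nu>1 \), such that \( Z=O(\abs\nu^{-3/2}) \). Then \( Z=0 \).
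\end{lemma}

\begin{proof}
  Proposition~\ref{prop:local}, applied at the scale \( \abs\nu \), and
  linear estimates give \( \partial^kZ=O(\abs\nu^{-3/2-k}) \). By
  \eqref{eq:E}, the Euclidean Laplacian of \( Z \) is
  \( O(\abs\nu^{-5}) \). Thus \( Z=Z_0\abs\nu^{-2}+O(\abs\nu^{-5/2}) \)
  for a constant matrix \( Z_0 \), and the expansion may be
  differentiated. As \( Z \) is divergence-free, \( Z_0=0 \).

  Now \( \tr(I-B) \) is non-negative and superharmonic, while
  \( \abs\nu^{-9/4} \) is subharmonic near infinity. If \( \tr(I-B) \)
  were not identically zero, it would be positive, and so at least
  \( c\abs\nu^{-9/4} \) near infinity. This contradicts the expansion.
\end{proof}

\begin{lemma}
  \label{lem:exterior}
  Let \( V \) be a solution on \( \bR^4 \) that tends to \( I \), with
  source satisfying \eqref{eq:decay}. Then
  \( \abs Z\leqslant C\abs\nu^{-3/4} \) for \( \abs\nu\geqslant R_0 \), and
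  \( B_{\cB(x,1)}\approx I \) for all \( x \). The constants depend only
  on \( K \) and~\( R \).
\end{lemma}

\begin{proof}
  Put \( \mathcal L=V^{kl}\partial_k\partial_l \). Choose \( C_1 \) large
  and then \( \delta_0 \) small. Where \( \abs Z\leqslant\delta_0 \), we
  then have
  \begin{equation*}
    \mathcal L(\pm Z^{ij}+C_1\abs Z^2)\geqslant-C\abs\Gamma,\qquad
    \mathcal L\abs\nu^{-\beta}\leqslant-c\abs\nu^{-\beta-2}
    \quad(\beta=\tfrac34,\tfrac32).
  \end{equation*}
  Let \( \rho\geqslant R \) be least such that \( \abs Z\leqslant\delta_0 \)
  for \( \abs\nu\geqslant\rho \). The maximum principle gives
  \begin{equation}
    \label{eq:barrier}
    \abs Z\leqslant C(\rho/\abs\nu)^{3/2}+C(K,R)\abs\nu^{-3/4}
    \qquad\text{for \( \abs\nu\geqslant\rho \)},
  \end{equation}
  where the second term may be omitted if \( \Gamma=0 \).

  Suppose \( \rho_j\to\infty \) for a sequence of solutions. The solutions
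  \( V_j(\rho_j\nu) \) have sources \( \rho_j^2\Gamma_j(\rho_j\nu) \), which
  tend to zero in \( C^2 \) away from the origin. By
  Proposition~\ref{prop:local}, a subsequence converges on a
  neighbourhood of \( \{\abs\nu\geqslant1\} \). The limit satisfies the
  hypotheses of Lemma~\ref{lem:mass}, by \eqref{eq:barrier}, but has
  \( \abs Z=\delta_0 \) somewhere on the unit sphere. This is impossible,
  so \( \rho\leqslant R_0 \) for some \( R_0(K,R) \), and the first claim
  follows.

  Let \( x\in D(0,R_0) \), and let \( r \) be its geodesic distance from the
  boundary of this ball. Then \( \abs{\cB(x,r)}\lesssim R_0^4 \). Outside
  \( D(0,R_0) \) we have \( h\approx I \), so
  \( \abs{\cB(x,2r)}\gtrsim r^4 \). By Proposition~\ref{prop:ball}(ii) and
  doubling, these two volumes are comparable, so \( r\lesssim R_0 \). Thus
  \( \cB=\cB(x,CR_0) \) contains a point where \( B\approx I \), giving
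  \( B_\cB\gtrsim I \). Also \( B_\cB\lesssim I \), since
  \( B\leqslant I \). Doubling gives the second claim, which is clear for
  the remaining points~\( x \).
\end{proof}

\begin{theorem}
  \label{thm:smooth}
  Every source \( \Gamma \) as above is the source of a complete solution
  \( V\geqslant I \) on \( \bR^4 \). It has \( B_{\cB(x,1)}\approx I \) for
  all \( x \), with constants depending only on \( K \) and \( R \).
\end{theorem}

\begin{proof}
  Let \( C^{k,1/2}_{-\beta} \) be the weighted H\"older space of symmetric
  tensors that are \( O(\abs\nu^{-\beta}) \) at infinity. Let
  \( \mathcal X\subset C^{2,1/2}_{-1/2} \) and
  \( \mathcal Y\subset C^{0,1/2}_{-5/2} \) be the closed subspaces of
  divergence-free tensors. Then \( Z\mapsto E(I+Z) \) is a smooth map to
  \( \mathcal Y \) from the convex open set of \( Z\in\mathcal X \) with
  \( I+Z>0 \).

  Its derivative at \( 0 \) is the Euclidean Laplacian. This is an
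  isomorphism of the weighted spaces. It restricts to an isomorphism
  \( \mathcal X\to\mathcal Y \), because a decaying harmonic divergence
  vanishes. At a general \( Z \), the derivative on all symmetric tensors
  is the sum of the isomorphism \( \mathcal L \) and a compact operator.
  So its restriction \( \mathcal X\to\mathcal Y \) has finite-dimensional
  kernel and closed range. The index of such operators is locally
  constant, so by convexity it is always zero.

  Consider the equations \( E(I+Z)=-2\pi t\Gamma \), for
  \( t\in[0,1] \). Their solutions are smooth and satisfy
  Lemma~\ref{lem:exterior}. By Proposition~\ref{prop:local},
  \( \abs{\nabla B} \) is bounded in terms of \( \Gamma \). Together with
  \( B_{\cB(x,1)}\approx I \), this bounds \( V \) pointwise. Schauder
  estimates then bound \( Z \) in \( C^{3}_{-3/4} \). Hence the set of all
  solutions \( (t,Z) \) is compact in \( [0,1]\times\mathcal X \), and stays
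  away from the boundary of the domain.

  A Fredholm map is proper on a neighbourhood of a compact set, so the
  mod~\( 2 \) degree of Smale~\cite{Smale,Quinn} is defined and is
  independent of \( t \). For \( t=0 \), inequality \eqref{eq:barrier} and
  Lemma~\ref{lem:mass} show that \( Z \) vanishes near infinity, and then
  everywhere by the strong maximum principle for \( \tr(I-B) \). This one
  solution is non-degenerate. So the degree is one, and there is a
  solution for \( t=1 \).
\end{proof}

\section{The conical limit}
\label{sec:limit}

Proposition~\ref{prop:ball}(iii) places a geodesic ball inside an
ellipsoid. We also need to know that it contains a comparable ellipsoid.
For this we use the structure theory of Cheeger and
Colding~\cite{CC96,CC}, which applies to the Ricci-flat manifolds of
Theorem~\ref{thm:compact}. As before, \( \cB(x,r) \) is a ball in the
orbit space.

\begin{proposition}
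  \label{prop:open}
  Let \( M \) be as in Theorem~\ref{thm:compact}. Suppose the ball in
  \( M \) with centre \( x \) and radius \( r_0 \) is relatively compact,
  with volume at least \( \kappa r_0^8 \). Then there is a \( c>0 \),
  depending only on \( \kappa \), such that \( \cB=\cB(x,r) \) contains
  \( \nu(x)+c\cE_\cB \) for all \( r\leqslant cr_0 \).
\end{proposition}

\begin{proof}
  Take \( \nu(x)=0 \). Let \( \norm\any_r \) be the norm dual to
  \( \xi\mapsto\sup_{\cB(x,r)}\abs{\xi(\nu)} \). A normalised ball is
  Euclidean bounded and has \( \abs\cB\gtrsim1 \). So the unit ball of
  \( \norm\any_r \) is comparable to \( \cE_{\cB(x,r)} \), and
  \( \norm\any_r\approx\norm\any_{2r} \). The components of \( \nu \) are
  harmonic functions on~\( M \).

  We first claim that \( \max_\gamma\norm\nu_r\gtrsim1 \) for each
  minimising geodesic \( \gamma \) in the orbit space that starts at
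  \( x \) and has length \( r \). If not, take a sequence of
  counterexamples. Normalise the ball of radius \( \sigma_jr_j \) about the
  midpoint of \( \gamma_j \), where \( \sigma_j\to0 \). By doubling, if
  \( \sigma_j \) tends to zero slowly enough, then the oscillation of the
  normalised \( \nu \) on \( \gamma_j \) still tends to zero.

  Lift \( \gamma_j \) horizontally. The limit of the manifolds splits as
  \( \bR\times X' \), along the limit of these lifts. Apply the proof of
  the almost splitting theorem~\cite{CC96} to the distances from the
  orbits of the two end points. It gives invariant harmonic functions
  \( b_j \), converging to the coordinate \( t \) on \( \bR \), with
  \( \abs{\nabla b_j}\to1 \) and \( \Hess b_j\to0 \) in the \( L^2 \) mean on
  each ball. The normalised Killing fields \( U_i \) are locally bounded,
  and invariance gives \( \nabla_{\nabla b_j}U_i=\nabla_{U_i}\nabla b_j \).
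  Each \( d\nu_i \) is the contraction of the parallel form \( \Phi \) with
  three of the \( U_i \). Therefore
  \( \abs{\Hess\nu(\nabla b_j,\any)}\lesssim\abs{\Hess b_j} \), and so
  \begin{equation*}
    \abs{\nabla(d\nu(\nabla b_j))}\lesssim\abs{\Hess b_j}.
  \end{equation*}
  By the Poincar\'e inequality, a subsequence of \( d\nu(\nabla b_j) \)
  converges in \( L^2 \) to a constant vector \( v \). We have \( v\ne0 \),
  because \( \nabla b_j \) is horizontal and \( h\approx I \) on half of the
  unit ball. Thus the limit harmonic map satisfies
  \( \partial\nu/\partial t=v \). It is not constant on the line, a
  contradiction. This proves the claim.

  Now suppose the proposition fails. Then there is a sequence with
  \( r_j/r_0\to0 \), and vectors \( v_j\notin\cB(x_j,r_j) \) with
  \( \norm{v_j}_{r_j}\to0 \). The segment from \( 0 \) to \( v_j \) meets the
  boundary of \( \cB(x_j,sr_j) \) for each \( s\leqslant1 \). Normalise
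  \( \cB(x_j,r_j) \) and pass to a limit. We get a non-collapsed Ricci limit
  space \( (X,x) \) and a harmonic map \( \nu\colon X\to\bR^4 \) with
  \( \nu(x)=0 \). Its norms \( \norm\any_s \), defined using balls of
  \( X \), satisfy \( \norm\any_s\approx\norm\any_{2s} \). Moreover, by the
  claim,
  \begin{itemize}
  \item[\( (*) \)] for each small \( s \), there is a minimising geodesic of
    length \( s \) from \( x \) to a zero of \( \nu \), on which
    \( \max\norm\nu_s\gtrsim1 \).
  \end{itemize}
  These properties pass to any tangent cone at \( x \), when \( \nu \) is
  renormalised linearly using \( \norm\any_s \). By~\cite{CC}, we may thus
  assume that \( X \) is a metric cone with vertex \( x \).

  On a cone, harmonic functions are sums of homogeneous ones. Choose a
  basis of the span of the \( \nu_i \) adapted to the order of vanishing at
  \( x \). The leading terms are linearly independent. After one more
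  blow-up, we may therefore assume that each \( \nu_i \) is homogeneous. The
  zero set of \( \nu \) is then a union of rays from the vertex, and the
  geodesics from the vertex are rays. This contradicts~\( (*) \).
\end{proof}

We can now prove our main result.

\begin{theorem}
  \label{thm:main}
  Let \( \ell_p=x_p+\bR u_p \), \( p=1,\dots,n \), be pairwise disjoint
  lines, where the primitive vectors \( u_p\in\bZ^4 \) span \( \bR^4 \).
  Then there is a complete toric \( \Spin(7) \)-manifold \( M \) with
  Euclidean volume growth whose multi-moment map induces a homeomorphism
  \( M/T^4\to\bR^4 \). The special orbits are those over the lines, and the
  stabiliser over \( \ell_p \) is the circle generated by \( u_p \).

  If no two of the lines are parallel, then \( M \) is asymptotically
  conical. In this case, both \( M \) and its asymptotic cone have
  restricted holonomy equal to \( \Spin(7) \).
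\end{theorem}

\begin{proof}
  Constants may now depend on the lines. For small \( \eta>0 \), consider
  the source \( \sum_p[\eta x_p,u_p] \). We modify it far out, so that it
  decays. Fix a large \( R_1 \), and cut each line at the points
  \( y_p^\pm=\eta x_p\pm R_1u_p \). Let \( [y,v]_+ \) be the part of
  \( [y,v] \) with \( t\geqslant0 \); its divergence is \( v\,\delta_y \).
  Replace the two unbounded pieces of the line by
  \begin{equation*}
    \int[y_p^\pm,v]_+\,\chi_p^\pm(v)\,dv,
  \end{equation*}
  where \( \chi_p^\pm\geqslant0 \) is smooth, is supported near
  \( \pm u_p \), and has \( \int v\,\chi_p^\pm(v)\,dv=\pm u_p \). Each of
  these terms is smooth away from \( y_p^\pm \), and is homogeneous of
  degree \( -3 \) about that point. The total measure is divergence-free
  and positive semi-definite, and is unchanged on \( D(0,3) \).

  Its mollification at scale \( \varepsilon \) satisfies \eqref{eq:decay},
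  with \( K \) and \( R \) independent of \( \eta \) and \( \varepsilon \).
  Theorem~\ref{thm:smooth} gives solutions \( V_{\eta,\varepsilon} \) with
  \( B_{\cB(x,1)}\approx I \), uniformly in both parameters.

  Fix \( \eta \) and let \( \varepsilon\to0 \). Theorem~\ref{thm:compact}
  gives a smooth manifold \( M_\eta \) over \( D(0,2) \). Since
  \( h\geqslant I \), the unit ball of \( M_\eta \) about a point over the
  origin is relatively compact. Since \( B\leqslant I \), it contains a
  fixed portion of each orbit over \( \cB(0,\frac12) \). So its volume is
  bounded below, independently of \( \eta \), and
  Proposition~\ref{prop:open} applies with a uniform constant.

  Distances converge as \( \varepsilon\to0 \). So we may choose
  \( \varepsilon=\varepsilon(\eta) \) small enough that the balls
  \( \cB_s=\cB(0,s) \) of \( V_{\eta,\varepsilon} \) satisfy
  \begin{equation}
    \label{eq:sandwich}
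    c\cE_{\cB_s}\subset\cB_s\subset C\cE_{\cB_s}
    \qquad\text{for \( \eta\leqslant s\leqslant c \).}
  \end{equation}
  We also take \( \varepsilon \) negligible compared with \( \eta \) and with
  these ellipsoids.

  Suppose that \( \frac c4\cE_{\cB_s} \) contains all the points
  \( \eta x_p \), and normalise \( \cB_s \). By \eqref{eq:rescale}, the lines
  of the source acquire direction vectors \( u_p' \) with
  \( \abs{u'_p}^2=B_{\cB_s}(u_p,u_p)/s^2 \). They meet \( D(0,c/4) \), while
  \( D(0,c)\subset\cB_s \). Test the second expression in \eqref{eq:E} with a
  cut-off function supported in \( D(0,c) \). As \( V\gtrsim I \), its
  two-by-two minors are \( \lesssim\det V \). This gives
  \begin{equation*}
    \sum_p\abs{u_p'}\lesssim\int_{D(0,c)}\det V\,d\nu\lesssim1 .
  \end{equation*}
  The \( u_p \) span, so in the original coordinates
  \( B_{\cB_s}\lesssim s^2I \). On the other hand, \ref{it:BG} gives
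  \( \mu(\cB_s)\gtrsim s^8 \), and so \( \det B_{\cB_s}\gtrsim s^8 \) by
  Proposition~\ref{prop:ball}. Hence
  \begin{equation}
    \label{eq:conical}
    B_{\cB_s}\approx s^2I,\qquad \mu(\cB_s)\approx s^8,\qquad
    D(0,cs^4)\subset\cB_s\subset D(0,Cs^4),
  \end{equation}
  with constants independent of \( s \) and \( \eta \).

  For small \( \eta \), our supposition holds at \( s=c \). If it holds at
  \( s \), then by \eqref{eq:conical} and doubling it holds on
  \( [s/2,s] \), provided that \( s^4\geqslant C\eta \). So \eqref{eq:conical}
  is valid whenever \( C\eta^{1/4}\leqslant s\leqslant c \).

  Now pass to the solutions \( \eta^{1/2}V_{\eta,\varepsilon}(\eta\nu) \).
  This rescaling multiplies distances by \( \eta^{-1/4} \), and takes
  \( [\eta x_p,u_p] \) to \( [x_p,u_p] \). The estimates \eqref{eq:conical}
  keep their form, and now hold for
  \( C\leqslant s\leqslant c\eta^{-1/4} \). By doubling, \ref{it:H1} and
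  \ref{it:H2} hold on \( \cU=\bR^4 \) as \( \eta\to0 \).
  Theorem~\ref{thm:compact} gives a toric \( \Spin(7) \)-manifold \( M \) over
  \( \bR^4 \), with the required stabilisers, which satisfies
  \eqref{eq:conical} for all large \( s \). In particular, \( M \) is
  complete. The orbits over \( \cB_s \) have diameter \( \lesssim s \), so the
  volume of a ball of radius \( s \) in \( M \) is comparable to \( s^8 \).

  Suppose no two lines are parallel. Rescale again, in the same way, so that
  a large radius \( s \) becomes \( 1 \). On a fixed annulus the lines are
  then uniformly separated, and \ref{it:H2} holds with uniform constants.
  The curvature bound of Theorem~\ref{thm:compact} shows that the curvature
  of \( M \) is \( O(s^{-2}) \) at distance \( s \). Therefore every tangent
  cone at infinity, which is a metric cone by~\cite{CC96}, has a smooth link,
  and the convergence is smooth away from the vertex. Colding and
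  Minicozzi~\cite{CM} proved that a Ricci-flat manifold of Euclidean volume
  growth with one such tangent cone has a unique tangent cone at infinity. So
  \( M \) is asymptotically conical.

  The cone inherits a parallel form \( \Phi \). By \eqref{eq:conical}, it also
  inherits four linearly independent commuting Killing fields that preserve
  \( \Phi \) and the radius. The link has positive Ricci curvature, so after
  passing to a finite cover we may assume it is simply-connected. If the
  holonomy is not \( \Spin(7) \), then it is trivial, \( \Sp(2) \) or
  \( \SU(4) \), see~\cite{Bar}. None of these is possible, cf.~\cite{RS}. The
  first would give an abelian subalgebra of dimension four in
  \( \mathfrak{spin}(7) \). The second would give a tri-Hamiltonian
  three-torus on a hyperK\"ahler eight-manifold. In the third case the four
  fields preserve the holomorphic volume form, while the Reeb field does not;
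  this would give a Hamiltonian five-torus on a K\"ahler eight-manifold. So
  the cone has holonomy \( \Spin(7) \). Its restricted holonomy group is
  conjugate to a subgroup of that of \( M \), by smooth convergence, and the
  theorem follows.
\end{proof}

\subsection{Topology of the examples}

The topology of \( M \) can be read off from the lines. The complement of
the lines in \( \bR^4 \) is simply-connected, the principal bundle over it
has Chern class \( u_p \) on the sphere linking \( \ell_p \), and the special
orbits have codimension four. Hence
\( \pi_1(M)=\bZ^4/\langle u_1,\dots,u_n\rangle \).

For \( q\geqslant1 \), the sheaf \( R^q\nu_*\bR \) is the kernel of a
surjection from the constant sheaf \( \Lambda^q(\bR^4)^* \) to the sum of the
constant sheaves \( \Lambda^{q-1}(\bR^4/\bR u_p)^* \) on the lines, given by
contraction with the \( u_p \). As the \( u_p \) span, this kernel has
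cohomology only in degree one, of dimension
\( n\binom3{q-1}-\binom4q \). So the Leray spectral sequence degenerates.

When no two lines are parallel, the link of the cone is homotopy equivalent to
\( \nu^{-1}(S^3_\rho) \), for a large Euclidean sphere \( S^3_\rho \). Off a set
of codimension four, this is a principal \( T^4 \)-bundle over a three-sphere
with \( 2n \) punctures. Its Chern classes span a four-dimensional subspace of
the \( (2n-1) \)-dimensional second cohomology of the base, so the link has
\( b_2=2n-5 \).

For every \( n\geqslant4 \) we may choose pairwise non-parallel primitive
vectors that include a basis of \( \bZ^4 \). Lines in these directions through
generic points are disjoint. We have therefore shown:

\begin{theorem}
  For each \( n\geqslant4 \) there is a simply-connected asymptotically conical
  toric manifold with holonomy \( \Spin(7) \) and Betti numbers
  \begin{equation*}
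    (b_2,b_3,b_4,b_5)=(n-4,\ 3n-6,\ 3n-4,\ n-1).
  \end{equation*}
  Its asymptotic cone has holonomy \( \Spin(7) \), and the link has
  \( b_2=2n-5 \). In particular, there are infinitely many homotopy types of
  such manifolds, and infinitely many cones occur. \qed
\end{theorem}

\end{document}
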